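\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{uthm}{Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\cod}{cod}
\def\N{\mathcal N}
\def\M{\mathcal M}
\def\K{\mathcal K}
\def\eps{\varepsilon}

\title{Ancestor ideals of small integer polynomials, and Wirsing's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\xi$ be a transcendental real number, let $n\ge 2$, and let $\omega_n^*(\xi)$ denote the exponent of approximation to $\xi$ by algebraic numbers of degree at most $n$. Wirsing asked in 1961 whether $\omega_n^*(\xi)\ge n$. For large $n$ the best lower bound has been that of Po\"els, $n/(2-\log 2)\approx 0.765\,n$. We prove that
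\[
\omega_n^*(\xi)\ge (5n-1)/6
\]
(Theorem \ref{main}). This confirms Po\"els's expectation that his constant is not optimal. Wirsing's question itself remains open.

We regard the integer polynomials that are small at $\xi$ as binary forms, and we sort the vector spaces $V$ they span by Iarrobino's invariant $\tau(V)$, which counts the generators of the ancestor ideal. When $\tau(V)\ge 3$ the Hilbert function falls quickly. When $\tau(V)=2$ the ancestor ideal is a complete intersection, and a Bezoutian turns the generator of its inverse system into a new integer polynomial that is small at $\xi$ (Theorem \ref{dichotomy}).
\end{abstract}

\tableofcontents

\section{Introduction}
Section \ref{defs} introduces the two exponents of approximation that we compare, and the invariant $\tau$ of a space of binary forms. Section \ref{background} states the results and places them in the literature. In Section \ref{norms} we attach Hilbert functions to a norm on polynomials. Section \ref{ideals} is the core of the paper. There we associate to a counterexample to Wirsing's inequality a family of graded ideals (Section \ref{hilb}), we study their inverse systems by means of a Bezoutian (Section \ref{bezout}), and we analyze the complete intersection case (Section \ref{ci}). In Section \ref{proofsec} we deduce the lower bound for $\omega_n^*(\xi)$, and Section \ref{problems} lists some questions.

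\subsection{Two exponents, and the invariant $\tau$}\label{defs}
We fix a transcendental real number $\xi$ and an integer $n\ge 2$. For a real polynomial $F$ we write $\|F\|$ for the largest absolute value of a coefficient. For polynomials of bounded degree we have Gelfond's estimate \cite[Lemma A.3]{Bu}
\begin{equation}\label{gelfond}
\|F_1F_2\|\asymp\|F_1\|\,\|F_2\| .
\end{equation}
The height $\mathrm{ht}(\alpha)$ of an algebraic number $\alpha\in\mathbb C$ is $\|F\|$, where $F$ is its minimal polynomial over $\mathbb Z$.

\begin{definition}
The exponent $\omega_n^*(\xi)$ is the supremum of the $\omega$ such that $|\xi-\alpha|\le \mathrm{ht}(\alpha)^{-\omega-1}$ for infinitely many algebraic $\alpha$ of degree at most $n$. The exponent $\omega_n(\xi)$ is the supremum of the $\omega$ such that $|F(\xi)|\le\|F\|^{-\omega}$ for infinitely many $F\in\mathbb Z[x]$ of degree at most $n$.
\end{definition}

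Since we seek a lower bound, we assume that $\omega_n^*(\xi)$ is finite, and we set
\begin{equation}
w=\omega_n^*(\xi)+1,\qquad \nu=\frac{n+1}{w},\qquad \Omega=\frac{\omega_n(\xi)+1}{w}.
\end{equation}
Wirsing proved that $\omega_n^*(\xi)\ge(\omega_n(\xi)+1)/2$ (\cite{W}, \cite[Theorem 3.4]{Bu}). Hence $\Omega<2$. His question is whether $\nu\le 1$.

Let $R=\mathbb Q[x,y]$. By setting $y=1$ we identify the space $R_N$ of degree-$N$ forms with the polynomials in $x$ of degree at most $N$. For a subspace $V\subset R_N$ we write $\cod V$ for its codimension and $V^\perp$ for the space of linear functionals on $R_N$ that vanish on it. We let $R_iV\subset R_{N+i}$ be the span of the products, so $R_1V=V+xV$, and we let $R_{-i}V=\{F\in R_{N-i}\mid R_iF\subset V\}$. For a functional $\Phi$ and a polynomial $C$, the contraction $C\circ\Phi$ is the functional $F\mapsto\Phi(CF)$.

\begin{definition}[Iarrobino \cite{I}]
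The \emph{ancestor ideal} of $V\subset R_N$ is $\overline V=\bigoplus_{i\ge -N}R_iV$. We put $\tau(V)=\dim R_1V-\dim V$.
\end{definition}

\begin{lemma}\label{tau}{\rm\cite[Lemma 2.2, Proposition 2.3]{I}}
Let $0\ne V\subset R_N$.
\begin{enumerate}[i.]
\item The ideal $\overline V$ has $\tau(V)$ minimal generators, and $\cod R_1V=\cod V+1-\tau(V)$.
\item We have $1\le\tau(R_1V)\le\tau(V)$.
\item If $\tau(V)=1$, then $V$ consists of the multiples of one form of degree $\cod V$.
\end{enumerate}
\end{lemma}

\begin{corollary}\label{tautwo}
Let $0\ne V\subset R_N$ have codimension $B>0$, and suppose that the forms in $V$ have no common factor. Then $\tau(V)\ge 2$. If $\tau(V)=2$, then $R_{B-1}V$ is a hyperplane in $R_{N+B-1}$.
\end{corollary}
\begin{proof}
The first assertion is Lemma \ref{tau}(iii), and it applies equally to each $R_iV$, $i\ge0$, that is a proper subspace. If $\tau(V)=2$, all these spaces have $\tau=2$ by (ii). By (i) the codimension then drops by exactly one at each step.
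\end{proof}

In the case $\tau(V)=2$ the ideal $\overline V$ is a complete intersection, and an equation $\Psi$ of the hyperplane generates its Macaulay inverse system.

\begin{example}
The spaces $V=\langle x^3,y^3\rangle$ and $V'=\langle x^4,x^2y^2,y^4\rangle$ both have codimension two. We have $\tau(V)=2$, and $\Psi$ is the coefficient of $x^2y^2$. We have $\tau(V')=3$, and already $R_1V'=R_5$.
\end{example}

Two observations guide the proof. First, if $\omega_n^*(\xi)<n$, then an integer polynomial that is very small at $\xi$ must also have small derivative there. Thus a condition on the derivative shrinks a convex body without removing lattice points, and this forces the dual lattice to contain short functionals. Second, $\tau$ limits how short these functionals can be. If $\tau\ge3$, they disappear quickly when the degree is raised. If $\tau=2$, they are all contractions of a single $\Psi$, and it is costly for them to detect both $F(\xi)$ and $F'(\xi)$.

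\subsection{Background and main results}\label{background}
Wirsing \cite{W} proved $\omega_n^*(\xi)\ge(n+1)/2$ and asked whether $\omega_n^*(\xi)\ge n$. Davenport and Schmidt \cite{DS1} showed this for $n=2$, and it is unknown for every $n\ge3$. For sixty years the lower bounds had the form $n/2+O(1)$; see \cite{T} and \cite[Chapter 3]{Bu}. Badziahin and Schleischitz \cite{BS} then obtained $n/\sqrt3$ for $n\ge 4$, and Po\"els \cite{P1} obtained $n/(2-\log2)$. The last is the current record (see the introductions of \cite{Di,DK}). Po\"els states in \cite{P1} that he believes his constant is not optimal.

Theorem A below is Theorem \ref{main}. Theorems B and C are Theorems \ref{descent} and \ref{dichotomy}.

\begin{uthm}[A]
For every $n\ge2$ and every transcendental real $\xi$ we have $\omega_n^*(\xi)\ge(5n-1)/6$.
\end{uthm}

This exceeds Po\"els's bound for all $n\ge3$. As his bound exceeds those of \cite{T} from $n=7$ on, Theorem A improves on all the earlier bounds for $n\ge 7$.

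Suppose that $\nu>1$. In Section \ref{hilb} we construct a number $t$ with $\nu\le t<2$, and a convex piecewise linear function $g\ge0$ with $g(1)=t-\nu$. Its right derivative is $-c(h)$, where $wc(h)$ is a value of a Hilbert function. Theorem A follows by integrating two inequalities for $g$.

\begin{uthm}[B]
For $1\le h<t$ we have $g(h)+t-h\le c(h)(1+1/t-h)$.
\end{uthm}

\begin{uthm}[C]
Let $1\le h<t$. Either $g(h)+2(t-h)\le c(h)(2-h)$, or $g$ satisfies the explicit lower bound \eqref{alt2} at some point $h-\delta$.
\end{uthm}

We owe the starting point to Po\"els \cite{P1}. He chooses an irreducible polynomial of extremal exponent and a coprime companion, and he uses all the successive minima at that scale. In our notation, his generalized resultants give the inequality $g(h)+t-h\le c(h)(2-h)$ (Remark \ref{poels}). The concavity of $i\mapsto\dim R_iV$, which is Lemma \ref{tau}(ii), was brought into Diophantine approximation by Po\"els and Roy \cite{PR} in dual form, and by Po\"els \cite{P2}. In \cite{P1} it supplies the bound $\tau\ge2$. The passage to the dual lattice goes back to Davenport and Schmidt \cite{DS2}, and the algebra of the Bezoutian is classical.

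From \cite{I} we take the idea of treating spaces of forms according to the exact value of $\tau$, through the structure of the ancestor ideal. The new steps are the descent by the Bezoutian in Theorem B and the arithmetic of the case $\tau=2$ in Proposition \ref{key}.

\subsection{The Hilbert function of a norm}\label{norms}
We work along a sequence $X=(X_1,X_2,\ldots)$ of real numbers tending to infinity, to be chosen in Lemma \ref{pair}. Polynomials, functionals, subspaces and norms may depend on the index, which we suppress. To avoid extracting subsequences we fix a nonprincipal ultrafilter on the indices, and each assertion is meant for a set of indices in the ultrafilter. In particular a bounded integer, such as a dimension, may be treated as a constant. The \emph{exponent} of a sequence $a$ of real numbers is the limit along the ultrafilter
\[
v(a)=\lim\frac{\log|a|}{\log X}\in[-\infty,\infty].
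\]
We have $v(a+a')\le\max\{v(a),v(a')\}$, with equality if $v(a)\ne v(a')$. Nonzero constants have exponent zero. Since $\xi$ is fixed, $v(\|F\|)$ is also the largest exponent of a Taylor coefficient of $F$ at $\xi$. We write $u=x-\xi$.

\begin{definition}
Let $\N$ be a norm on the real polynomials of degree at most $N$, with $\|F\|\le\N(F)\le X^{O(1)}\|F\|$. Choose independent integer polynomials $F_0,\ldots,F_N$ that realize its successive minima. The numbers $\lambda_i=v(\N(F_i))$, with $0\le\lambda_0\le\cdots\le\lambda_N$, are the \emph{levels} of $\N$. For $h\ge0$ let $V_\N(N,h)\subset R_N$ be spanned by the $F_i$ with $\lambda_i\le h$, and put
\[
H_\N(N,h)=\cod V_\N(N,h),\qquad g_\N(N,h)=\frac1w\sum_i\max\{\lambda_i-h,0\}.
\]
\end{definition}

The function $g_\N$ increases with $\N$, and
\begin{equation}\label{integral}
g_\N(N,h)=g_\N(N,0)-\frac1w\int_0^hH_\N(N,h')\,dh'.
\end{equation}
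We denote the dual norm by $\N^*$. A functional is \emph{integral} if it takes integer values on integer polynomials.

\begin{lemma}\label{geom}
\begin{enumerate}[i.]
\item The space $V_\N(N,h)$ contains each integer polynomial $F\in R_N$ with $v(\N(F))\le h$.
\item The volume of the unit ball of $\N$ has exponent $-w\,g_\N(N,0)$.
\item The space $V_\N(N,h)^\perp$ has a basis of integral functionals whose dual norms have exponents $-\lambda_i$, one for each $i$ with $\lambda_i>h$.
\item If $\Phi_1,\ldots,\Phi_p$ are independent integral functionals with $v(\N^*(\Phi_i))\le-\ell_i$, then $w\,g_\N(N,h)\ge\sum_i(\ell_i-h)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the definition of successive minima, and (ii) is Minkowski's second theorem. By Mahler's duality theorem, the $i$-th smallest minimum of $\N$ times the $i$-th largest minimum of $\N^*$ lies between $1$ and $(N+1)!$. (For both theorems see \cite[Chapter VIII]{Ca}.) So the dual minima have exponents $-\lambda_N\le\cdots\le-\lambda_0$, which gives (iv). An integral $\Phi$ with $v(\N^*(\Phi))<-h$ vanishes on each $F_i$ with $\lambda_i\le h$, because $\Phi(F_i)$ is an integer of negative exponent. Counting dimensions gives (iii).
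\end{proof}

\section{The ideals of small polynomials}\label{ideals}
In this section we assume that $\nu>1$. Section \ref{hilb} constructs the ideals and raises the degree until $\tau=2$. Section \ref{bezout} proves Theorem B, and Section \ref{ci} proves Theorem C.

\subsection{The Hilbert functions}\label{hilb}
We begin by translating the definitions of the two exponents.

\begin{lemma}\label{gap}
Let $F\in R_n$ be a nonzero integer polynomial with $v(\|F\|)\le h<\infty$. Then
\begin{align}
v(F(\xi))&\ge(1-w\Omega)h,\label{lower}\\
v(F'(\xi))&\le v(F(\xi))+wh.\label{deriv}
\end{align}
\end{lemma}
\begin{proof}
Let $\eta>0$. We have $|F(\xi)|\gg\|F\|^{-\omega_n(\xi)-\eta}$, which gives \eqref{lower}. Each root $\alpha$ of $F$ satisfies $|\xi-\alpha|\gg\mathrm{ht}(\alpha)^{-w-\eta}\gg\|F\|^{-w-\eta}$, by \eqref{gelfond}. Now \eqref{deriv} follows from $F'(\xi)/F(\xi)=\sum_\alpha(\xi-\alpha)^{-1}$.
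\end{proof}

For real constants $r\ge s\ge0$ we consider, in every degree $N\ge n$, the norm
\[
\N_{r,s}(F)=\max\{\|F\|,\ X^{wr}|F(\xi)|,\ X^{ws}|F'(\xi)|\},
\]
and we write $V_{r,s},H_{r,s},g_{r,s}$ for the objects attached to it. By Lemma \ref{geom}(ii),
\begin{equation}\label{total}
g_{r,s}(N,0)=r+s.
\end{equation}
Since $\N_{r,s}(xF)\ll\N_{r,s}(F)$, Lemma \ref{geom}(i) shows that
\begin{equation}\label{ideal}
R_1V_{r,s}(N,h)\subset V_{r,s}(N+1,h).
\end{equation}
So for fixed $r,s,h$ these spaces are the components of a graded ideal of $R$.

\begin{lemma}\label{pair}
One can choose $X$, a number $t$ with $\nu\le t\le\Omega$, and coprime integer polynomials $P,Q$ with $\deg Q\le\deg P=n$, such that $v(\|P\|),v(\|Q\|)\le1$ and
\begin{equation}\label{PQ}
\begin{aligned}
v(P(\xi))&=1-w\Omega,&\qquad v(P'(\xi))&\le1-w(\Omega-1),\\
v(Q(\xi))&=1-wt,& v(Q'(\xi))&\le1-w(t-1),
\end{aligned}
\end{equation}
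and such that all levels of $\N_{t,0}$ in degree $n$ are at least $1$.
\end{lemma}
\begin{proof}
By \eqref{gelfond}, a bound $|F(\xi)|\gg\|F\|^{-\omega}$ with $\omega>0$ for the irreducible $F$ of degree at most $n$ implies the same bound for all nonzero $F$ of such degree. So there is a sequence $P_0$ of irreducible integer polynomials of degree at most $n$ such that $X=\|P_0\|$ tends to infinity and $v(P_0(\xi))=-\omega_n(\xi)=1-w\Omega$.

Among the nonzero integer polynomials of degree at most $n$ and height at most $X/\log X$, let $Q$ have the least absolute value at $\xi$. Define $t$ by $v(Q(\xi))=1-wt$. Dirichlet's box principle gives $v(Q(\xi))\le-n$, that is $t\ge\nu$, and \eqref{lower} gives $t\le\Omega$. A nonzero integer $F\in R_n$ with $v(\N_{t,0}(F))<1$ would contradict the choice of $Q$. This proves the assertion on levels.

By \eqref{gelfond} the irreducible $P_0$ does not divide $Q$. We take $P=(x-a)^{n-\deg P_0}P_0$, where $a\in\{0,\ldots,n\}$ is not a root of $Q$. The bounds on the derivatives are \eqref{deriv}.
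\end{proof}

\begin{definition}
We put $g(h)=g_{t,0}(n,h)$ and $c(h)=H_{t,0}(n,h)/w$.
\end{definition}

Thus $g$ is nonnegative, convex and piecewise linear, with right derivative $-c$. By Lemma \ref{pair},
\begin{equation}\label{linear}
g(h)=t-\nu h\qquad\text{for }0\le h\le1.
\end{equation}
For the rest of Section \ref{ideals} we fix $h$ with $1\le h<t$, and we set
\[
s=t-h,\qquad m=2-h,\qquad \N=\N_{t,s},\qquad I_N=V_{t,s}(N,h).
\]
Note that $0<s\le t-1$ and $0<m\le1$. By \eqref{PQ}, both $\N(P)$ and $\N(Q)$ have exponent at most $1$.

\begin{lemma}\label{free}
For $0\le h'\le h$ we have $V_{t,s}(n,h')=V_{t,0}(n,h')$ and $g_{t,s}(n,h')=g(h')+s$.
\end{lemma}
\begin{proof}
If an integer $F\in R_n$ has $v(\N_{t,0}(F))\le h'$, then \eqref{deriv} gives $v(F'(\xi))\le h'-wt+wh'\le h'-ws$. This shows the first equality. The second follows from \eqref{integral} and \eqref{total}.
\end{proof}

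\begin{lemma}\label{ascent}
There are integers $J,B\ge0$ such that $I_{n+J}$ has codimension $B$, such that $\tau(I_{n+J})=2$ if $B>0$, and such that $j=J/w$ and $b=B/w$ satisfy
\begin{equation}\label{ascenteq}
2j+b\le c(h),\qquad g(h)+s\le jm+g_{t,s}(n+J,h).
\end{equation}
\end{lemma}
\begin{proof}
Let $N\ge n$ and suppose that $I_N\ne R_N$. For $1\le h'\le h$ the proper subspace $V_{t,s}(N,h')$ contains $R_{N-n}P$ and $R_{N-n}Q$. Since $\deg P=n$, its forms have no common factor, so it has $\tau\ge2$ by Corollary \ref{tautwo}. By \eqref{ideal} and Lemma \ref{tau}(i), the difference $H_{t,s}(N+1,h')-H_{t,s}(N,h')$ is therefore at most $-1$ for $1\le h'\le h$. It is at most $1$ for $h'<1$. So \eqref{integral} and \eqref{total} give
\begin{equation}\label{step}
g_{t,s}(N,h)-g_{t,s}(N+1,h)\le\frac{1-(h-1)}{w}=\frac mw .
\end{equation}
Let $J\ge0$ be least such that $I_{n+J}=R_{n+J}$ or $\tau(I_{n+J})=2$. In each of the $J$ earlier degrees we have $\tau\ge3$, so the codimension drops by at least two. As $\cod I_n=wc(h)$, this gives the first inequality. The second follows from \eqref{step} and Lemma \ref{free}.
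\end{proof}

\begin{remark}\label{poels}
If one uses only $\tau\ge2$, and applies \eqref{step} until $I_N=R_N$, one finds $g(h)+s\le c(h)m$. Integrating as in Lemma \ref{first} below gives $\nu\le2t-1+\log(2-t)\le2-\log2$. This is the constant of \cite{P1}.
\end{remark}

\subsection{The Bezoutian}\label{bezout}
We now convert functionals into polynomials. The Bezoutian of $P$ and $Q$ is
\[
\beta(x,z)=\frac{P(x)Q(z)-P(z)Q(x)}{x-z}\in\mathbb Z[x,z].
\]
It is symmetric, of degree at most $n-1$ in each variable. The determinant of its $n\times n$ coefficient matrix is, up to sign, the resultant of $P$ and $Q$ times a power of the leading coefficient of $P$. Hence this matrix is invertible.

\begin{definition}
For a functional $\Phi$ on polynomials of degree at most $N$, where $N\ge n$, let $A_\Phi(x)$ be the result of applying $\Phi$ to $\beta(x,z)$ in the variable $z$.
\end{definition}

Thus $\deg A_\Phi<n$, and $A_\Phi$ has integer coefficients when $\Phi$ is integral. Moreover $A_\Phi=0$ if and only if $\Phi$ vanishes on $R_{n-1}$.

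\begin{lemma}\label{size}
Let $\Phi$ be a real functional with $v(\N^*(\Phi))\le0$. Then
\begin{equation}\label{coords}
v(\Phi(1))=w(t-\delta),\qquad v(\Phi(u))\le ws,\qquad v(\Phi(u^l))\le0\quad(l\ge2)
\end{equation}
for some $\delta\in[0,\infty]$, and
\[
v(\|A_\Phi\|)\le2,\qquad v(A_\Phi(\xi))\le2-w\min\{\Omega-1+\delta,\ h\}.
\]
\end{lemma}
\begin{proof}
The estimates \eqref{coords} come from $|\Phi(u^l)|\le\N^*(\Phi)\N(u^l)$. Write $P=\sum p_iu^i$, $Q=\sum q_iu^i$ and $\beta=\sum\beta_{il}(x-\xi)^i(z-\xi)^l$. Put $[i,l]=p_iq_l-p_lq_i$. Expanding the quotient gives
\[
\beta_{0l}=[l+1,0],\qquad \beta_{1l}=[l+2,0]+[l+1,1].
\]
All $\beta_{il}=\beta_{li}$ have exponent at most $2$. By \eqref{PQ}, and since $s\le t-1\le\Omega-1$,
\[
v(\beta_{0l})\le2-wt,\qquad v(\beta_{1l})\le2-ws,\qquad v(\beta_{00})\le2-w(t+\Omega-1).
\]
The coefficient of $u^i$ in $A_\Phi$ is $\sum_l\beta_{il}\Phi(u^l)$, and each term has exponent at most $2$. For $i=0$ the term $l=0$ has exponent at most $2-w(\Omega-1+\delta)$, and the other terms have exponent at most $2-wt+ws=2-wh$.
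\end{proof}

The polynomial $A_\Phi$ cannot have a better exponent of approximation than $P$. This bounds the levels.

\begin{theorem}{\sc Descent.}\label{descent}
For $1\le h<t$ we have $g(h)+t-h\le c(h)(1+1/t-h)$.
\end{theorem}
\begin{proof}
Let $\lambda>h$ be a level of $\N$ in degree $n$, and let $\Phi\in I_n^\perp$ be the corresponding integral functional of Lemma \ref{geom}(iii). Since $\Phi(P)=0$ and $\deg P=n$, it does not vanish on $R_{n-1}$. So $A_\Phi$ is a nonzero integer polynomial. We apply Lemma \ref{size} to $X^\lambda\Phi$. As $\Omega-1<1\le h$, we obtain
\[
v(\|A_\Phi\|)\le2-\lambda,\qquad v(A_\Phi(\xi))\le2-\lambda-w(\Omega-1).
\]
By \eqref{lower} we have $\Omega(2-\lambda)\ge\Omega-1$, so $\lambda\le1+1/\Omega\le1+1/t$. We now sum $\lambda-h$ over the $wc(h)$ levels exceeding $h$, and use Lemma \ref{free}.
\end{proof}

\subsection{The complete intersection case}\label{ci}
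We keep $J,B,j,b$ from Lemma \ref{ascent}, and we put $N=n+J$ and $V=I_N$. If $B>0$, then $\tau(V)=2$, and Corollary \ref{tautwo} gives a rational functional $\Psi$ on $R_{N+B-1}$ with kernel $R_{B-1}V$. We first show that the polynomials $A_\Phi$, for $\Phi\in V^\perp$, are then multiples of a single one.

\begin{lemma}\label{cyclic}
Suppose that $B>0$. We may scale $\Psi$ so that $D=A_\Psi$ is a primitive integer polynomial. For every real polynomial $C$ of degree less than $J+B$,
\begin{equation}\label{CD}
A_{C\circ\Psi}=CD.
\end{equation}
The map $C\mapsto C\circ\Psi$ is an isomorphism $R_{B-1}\to V^\perp$, and $C$ has integer coefficients whenever $C\circ\Psi$ is integral.
\end{lemma}
\begin{proof}
The functional $\Psi$ vanishes on $x^iP$ and $x^iQ$ for $0\le i<J+B$. These multiples of $P$ together with $R_{n-1}$ span $R_{N+B-1}$. So $\Psi$ does not vanish on $R_{n-1}$, and $A_\Psi\ne0$. We apply $\Psi$, in the variable $z$, to the identity
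\[
z^i(x-z)\beta(x,z)=P(x)z^iQ(z)-Q(x)z^iP(z)\qquad(0\le i<J+B-1).
\]
This gives $xA_{x^i\circ\Psi}=A_{x^{i+1}\circ\Psi}$, whence \eqref{CD}. The map $C\mapsto C\circ\Psi$ sends $R_{B-1}$ into $V^\perp$ and is injective by \eqref{CD}. Both spaces have dimension $B$. The last assertion follows from \eqref{CD} and Gauss's lemma.
\end{proof}

Our aim is the following inequality, in which $s$ has twice the coefficient it has in Remark \ref{poels}:
\begin{equation}\label{alt1}
g(h)+2s\le c(h)m.
\end{equation}
The next Proposition describes what happens when it fails.

\begin{proposition}\label{key}
Suppose that \eqref{alt1} fails. Then $b>0$, and there are real numbers $e>0$, $\sigma\ge0$ and $0\le\delta<1$ such that
\begin{align}
g(h)+s&\le jm+be,\label{k1}\\
\Bigl(1-\frac bt\Bigr)\sigma+\frac bt\,(t-1+\delta)&\le b(m-e),\label{k2}\\
(j+b)(e+\delta)&\le g(h-\delta)+\sigma.\label{k3}
\end{align}
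\end{proposition}
\begin{proof}
If $B=0$, then \eqref{ascenteq} gives $2(g(h)+s)\le c(h)m$, and \eqref{alt1} holds. So $B>0$. Let $\ell_1\ge\cdots\ge\ell_B$ be the levels of $\N$ in degree $N$ that exceed $h$, and let $e$ be the mean of the $\ell_i-h$. Then $g_{t,s}(N,h)=be$, and \eqref{k1} is \eqref{ascenteq}. By Lemmas \ref{geom}(iii) and \ref{cyclic}, the space $V^\perp$ has a basis of integral functionals $\Phi_i=C_i\circ\Psi$, $1\le i\le B$, with $C_i\in\mathbb Z[x]$ and $v(\N^*(\Phi_i))=-\ell_i$.

We first prove \eqref{k2}. Put $k=v(\|D\|)\ge0$. It is finite because $D$ divides $A_{\Phi_1}$. Consider the convex body
\[
\K=\{C\in\mathbb R[x]\mid \deg C<B,\ \N^*(C\circ\Psi)\le1\},
\]
where the dual norm is taken in degree $N$. By \eqref{CD}, \eqref{gelfond} and Lemma \ref{size}, each $C\in\K$ has $v(\|C\|)\le2-k$. Choose $C_0\in\K$ with $|C_0(\xi)|$ maximal, and put $\Phi_0=C_0\circ\Psi$. Define $\sigma,\delta\ge0$ by
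\[
v(C_0(\xi))=2-k-w\sigma,\qquad v(\Phi_0(1))=w(t-\delta).
\]
The determinant of the Taylor coefficients of $C_1,\ldots,C_B$ at $\xi$ equals the determinant of their ordinary coefficients, so it is a nonzero integer. Since $C_i/\N^*(\Phi_i)\in\K$, its exponent is at most $\sum_i(2-k-\ell_i)-w\sigma$. Hence $\sigma$ is finite, and
\begin{equation}\label{det}
bk+\sigma\le b(m-e).
\end{equation}
We have $v(D(\xi))\ge k-w\Omega k$ by \eqref{lower}. So Lemma \ref{size}, applied to $A_{\Phi_0}=C_0D$, gives
\begin{equation}\label{Dsmall}
\sigma+\Omega k\ge\min\{\Omega-1+\delta,\ h\}.
\end{equation}

Two cases lead back to \eqref{alt1}. If $\sigma\ge s$, then \eqref{k1} and \eqref{det} give $g(h)+2s\le(j+b)m\le c(h)m$. If $\Omega-1+\delta\ge h$, then, as $b\le\nu\le\Omega<2$,
\[
m-e\ge k+\frac\sigma b\ge\frac{\Omega k+\sigma}2\ge\frac h2\ge\frac m2,
\]
and \eqref{k1} gives $2(g(h)+s)\le(2j+b)m\le c(h)m$. We conclude that $\sigma<s$ and $\Omega-1+\delta<h$. Since $h<t\le\Omega$, it follows that $\delta<1$, and that
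\begin{equation}\label{rbig}
r:=t-\delta>s+\Omega-1\ge2s.
\end{equation}
Now \eqref{Dsmall} gives $k\ge1-(1-\delta+\sigma)/\Omega\ge(t-1+\delta-\sigma)/t$. Substituting in \eqref{det} we obtain \eqref{k2}.

For \eqref{k3} we introduce a second norm,
\[
\M(F)=\max\{\|F\|,\ |L(F)|,\ X^{w\sigma}|F'(\xi)|\},
\]
where $L(F)=\Phi_0(1)F(\xi)+\Phi_0(u)F'(\xi)$. If $v(L(F))\le0$ and $v(F'(\xi))\le-w\sigma$, then by \eqref{coords} and \eqref{rbig}
\begin{equation}\label{value}
v(F(\xi))\le w(s-\sigma-r)\le-w(s+\sigma).
\end{equation}
This has two consequences. First, up to a dilation of exponent zero, the unit ball of $\M$ is the parallelepiped on which $L(F)$, $X^{w\sigma}F'(\xi)$ and the Taylor coefficients of order at least two are bounded by $1$. Therefore
\begin{equation}\label{totalM}
g_\M(n,0)=r+\sigma.
\end{equation}
Second, $v(\M(F))\le0$ implies $v(\M(xF))\le0$, because $L(xF)=\xi L(F)+\Phi_0(u)F(\xi)$ and $(xF)'(\xi)=\xi F'(\xi)+F(\xi)$.

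\smallskip\noindent\emph{Claim a.} If $C\in\K$, $\Phi=C\circ\Psi$, $\deg F\le N$ and $v(\M(F))\le0$, then $v(\Phi(F))\le0$.

\smallskip\noindent\emph{Proof of Claim a.}
Since $\Phi$ and $\Phi_0$ are contractions of the same functional, we have
\[
\Phi(C_0u)=\Phi_0(Cu),\qquad \Phi(C_0)=\Phi_0(C).
\]
These are defined, as $B\le N$. We expand $C$ and $C_0$ in powers of $u$. Their coefficients have exponent at most $2-k$, so \eqref{coords} gives
\begin{align*}
v\bigl(C_0(\xi)\Phi(u)-C(\xi)\Phi_0(u)\bigr)&\le2-k,\\
v\bigl(C_0(\xi)\Phi(1)-C(\xi)\Phi_0(1)\bigr)&\le2-k+ws.
\end{align*}
Put $\theta=C(\xi)/C_0(\xi)$, so that $|\theta|\le1$. Dividing by $C_0(\xi)$ we find
\[
v(\Phi(u)-\theta\Phi_0(u))\le w\sigma,\qquad v(\Phi(1)-\theta\Phi_0(1))\le w(s+\sigma).
\]
We now expand $F$ in powers of $u$. By \eqref{value} and \eqref{coords}, each term of $\Phi(F)-\theta L(F)$ has exponent at most $0$. So does $\theta L(F)$, and the Claim follows.

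\smallskip\noindent\emph{Claim b.} We have $g_\M(n,h-\delta)\ge(j+b)(e+\delta)$.

\smallskip\noindent\emph{Proof of Claim b.}
For $0\le a\le J$ the functional $(x^aC_i)\circ\Psi$ on $R_n$ is $F\mapsto\Phi_i(x^aF)$. It is integral. By Claim a and the remark on $\M(xF)$, its dual norm for $\M$ has exponent at most $-\ell_i$. By \eqref{CD}, independent polynomials among the $x^aC_i$ give independent functionals on $R_n$.

Each nonzero space has $\tau\ge1$, so $\dim R_J\langle C_1,\ldots,C_i\rangle\ge J+i$. We may therefore choose $J+B$ independent polynomials as follows: first $C_1,xC_1,\ldots,x^JC_1$, and then for each $i=2,\ldots,B$ one polynomial $x^aC_{i'}$ with $i'\le i$. By Lemma \ref{geom}(iv),
\[
w\,g_\M(n,h-\delta)\ge J(\ell_1-h+\delta)+\sum_{i=1}^B(\ell_i-h+\delta)\ge(J+B)(e+\delta).
\]

\smallskip\noindent\emph{Claim c.} We have $g_\M(n,h-\delta)\le g(h-\delta)+\sigma$.

\smallskip\noindent\emph{Proof of Claim c.}
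Let $0\le h'<h-\delta=r-s$, and let $F\in R_n$ be a nonzero integer polynomial with $v(\M(F))\le h'$. By \eqref{deriv},
\[
ws+v(F'(\xi))<wr+v(F(\xi)).
\]
So the first term of $L(F)$ has larger exponent than the second, and $wr+v(F(\xi))=v(L(F))\le h'$. Hence $v(\N_{r,s}(F))\le h'$. This shows that $H_\M(n,h')\ge H_{r,s}(n,h')$. By \eqref{integral}, \eqref{total} and \eqref{totalM},
\[
g_\M(n,h-\delta)\le g_{r,s}(n,h-\delta)+\sigma-s.
\]
Finally $g_{r,s}(n,h-\delta)\le g_{t,s}(n,h-\delta)=g(h-\delta)+s$, by Lemma \ref{free}.

\smallskip
Claims b and c together give \eqref{k3}.
\end{proof}

The convexity of $g$ lets us eliminate $\sigma$.

\begin{theorem}\label{dichotomy}
Let $1\le h<t$, $s=t-h$ and $m=2-h$. Either $g(h)+2s\le c(h)m$, or there are $j\ge0$, $b>0$ and $0\le\delta<1$ such that $2j+b\le c(h)$ and, with $\kappa=(t-1+\delta)/t$,
\begin{equation}\label{alt2}
g(h)+s+b\kappa\le(j+b)m,\qquad (j+b)(m-\kappa+\delta)\le g(h-\delta).
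\end{equation}
\end{theorem}
\begin{proof}
Suppose that \eqref{alt1} fails, and fix $j,b,e$ as in Proposition \ref{key}. We have $0<b\le c(h)<\nu\le t$. So the pairs $(\sigma,\delta)$ of nonnegative numbers satisfying \eqref{k2} form a triangle, possibly reduced to a point. On this triangle $\delta<1$, because $m-e<1$. The function
\[
g(h-\delta)+\sigma-(j+b)(e+\delta)
\]
is convex, increases with $\sigma$, and is nonnegative at some point of the triangle. It is therefore nonnegative at an endpoint of the edge on which \eqref{k2} is an equality. So we may assume that \eqref{k2} is an equality, that \eqref{k3} holds, and that $\sigma\delta=0$.

Suppose that $\delta=0$. Then \eqref{k3} and \eqref{k1} give $\sigma\ge be-g(h)\ge s-jm$. Also $t-1\ge s-jm$. By \eqref{k2} the number $b(m-e)$ is a convex combination of $\sigma$ and $t-1$, so $s\le jm+b(m-e)$. Adding \eqref{k1} gives $g(h)+2s\le(2j+b)m$, which implies \eqref{alt1}, a contradiction.

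Hence $\sigma=0$ and $e=m-\kappa$. Now \eqref{k1} and \eqref{k3} become \eqref{alt2}.
\end{proof}

\section{Wirsing's problem}
In Section \ref{proofsec} we deduce Theorem A. The argument there is calculus: it uses only that $g$ is convex and nonnegative, and satisfies \eqref{linear} and Theorems \ref{descent} and \ref{dichotomy}.

\subsection{The lower bound for $\omega_n^*(\xi)$}\label{proofsec}
Theorem \ref{descent} disposes of the small values of $t$.

\begin{lemma}\label{first}
If $\nu>6/5$, then $t>1.248$.
\end{lemma}
\begin{proof}
Suppose that $t\le1.248$, and put $\rho=1+1/t$, so $\rho>t$. By Theorem \ref{descent}, the right derivative of $g(h)/(\rho-h)$ is at most $-(t-h)/(\rho-h)^2$ on $[1,t)$. Since $g(t)\ge0$,
\[
t(t-\nu)=\frac{g(1)}{\rho-1}\ge\int_1^t\frac{t-h}{(\rho-h)^2}\,dh=-\log(1+t-t^2)-t(t-1).
\]
The logarithm is negative and $1/t>0.8$, so
\[
\nu\le2t-1+0.8\log(1+t-t^2).
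\]
On $[1,1.248]$ the right side has derivative at least $2-1.2/0.69>0$. At $t=1.248$ its value is $1.496+0.8\log0.690496=1.1997\ldots$, which is less than $6/5$. This is a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $n\ge2$ and let $\xi$ be a transcendental real number. Then $\omega_n^*(\xi)\ge(5n-1)/6$.
\end{theorem}
\begin{proof}
We may assume that $\omega_n^*(\xi)$ is finite, and the assertion is then $\nu\le6/5$. Suppose that $\nu>6/5$, so that $1.248<t<2$. We compare $g$ with a solution of the differential equation suggested by \eqref{alt1}, and we apply Theorem \ref{dichotomy} at a point of contact.

Put $\eps=1/50$ and $t_0=t-\eps/2$. On $[1,t_0]$ let
\[
\gamma_0(z)=2(2-z)\log\frac{2-z}{2-t_0}-2(t_0-z).
\]
Then $\gamma_0(t_0)=\gamma_0'(t_0)=0$. For every constant $a$, the function $\gamma(z)=\gamma_0(z)+a(2-z)$ satisfies
\begin{equation}\label{ode}
-(2-z)\gamma'(z)=\gamma(z)+2(t_0-z),\qquad \gamma''(z)=\frac2{2-z}.
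\end{equation}
The quantity $t_0-\gamma_0(1)=3t_0-2+2\log(2-t_0)$ is largest at $t_0=4/3$, where it equals $2-2\log(3/2)<1.19$. Hence $\gamma_0(1)>t-6/5>g(1)$.

Let $a$ be the maximum of $(g(z)-\gamma_0(z))/(2-z)$ on $[1,t_0]$, and let it be attained at $z=h$. This function is negative at $1$ and nonnegative at $t_0$, so $a\ge0$ and $1<h\le t_0$. For this $a$ we have $g\le\gamma$ on $[1,t_0]$, with equality at $h$. As $g$ is convex, it follows that $c(h)\le-\gamma'(h)$. Write $G=g(h)$, $s=t-h$ and $m=2-h$. By \eqref{ode},
\begin{equation}\label{contact}
c(h)m\le-m\gamma'(h)=G+2s-\eps.
\end{equation}
Since $\gamma_0''\ge2/m$ on $[h,t_0]$, we also have
\begin{equation}\label{Glow}
G\ge\frac{(s-\eps/2)^2}m,\qquad\text{and so}\qquad m(G+\eps)\ge S:=s^2+(2-t)\eps.
\end{equation}

By \eqref{contact} the first alternative of Theorem \ref{dichotomy} fails. Take $j,b,\delta,\kappa$ from the second, and put $\mu=m-2\kappa$. Doubling the first inequality of \eqref{alt2} gives $2G+2s\le(2j+b)m+b\mu$. So by \eqref{contact}
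\begin{equation}\label{bmu}
b\mu\ge G+\eps,
\end{equation}
and in particular $\mu>0$. The two inequalities of \eqref{alt2} together give
\begin{equation}\label{master}
m\,g(h-\delta)\ge(G+s+b\kappa)(m-\kappa+\delta).
\end{equation}
Note that $\kappa-\delta=(t-1)(1-\delta)/t>0$. We show that \eqref{master} is impossible.

\smallskip\noindent\emph{Case 1: $h-\delta\ge1$.}
On $[h-\delta,h]$ we have $g\le\gamma$ and $\gamma''\le2/m$. So the left side of \eqref{master} is at most $mG+(G+2s-\eps)\delta+\delta^2$. Rearranging, we obtain
\[
\delta^2\ge\eps\delta-\kappa G+s(\mu+\kappa-\delta)+b\kappa(\mu+\kappa+\delta).
\]
The term containing $s$ is positive. Dropping it and using \eqref{bmu}, we find
\[
\delta^2\ge\eps(\kappa+\delta)(1+\kappa/\mu).
\]
Now $t>1.248$ gives $\kappa\ge0.198+0.8\delta$. Since $m\le1-\delta$, we have $0<\mu\le0.604-2.6\delta$. Therefore
\[
(0.198+1.8\delta)(0.802-1.8\delta)-50\delta^2(0.604-2.6\delta)\le0.
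\]
The left side equals
\[
130\,\delta(\delta-0.15)^2+\bigl(5.56\,\delta^2-1.8378\,\delta+0.158796\bigr).
\]
The quadratic in parentheses has discriminant $3.377\ldots-3.531\ldots<0$. So the expression is positive, a contradiction.

\smallskip\noindent\emph{Case 2: $h-\delta<1$.}
Here $1-\delta<m$, so $m-\kappa+\delta\ge m/t$. From $\kappa=(m-\mu)/2$, \eqref{bmu} and \eqref{Glow} we get $b\kappa\ge S/(2\mu)-(G+\eps)/2$. Thus \eqref{master} gives
\[
g(h-\delta)\ge\frac st+\frac{G-\eps}{2t}+\frac S{2t\mu}.
\]
On the other hand $h-\delta>0$ and $\delta=1-th/2-t\mu/2$. So by \eqref{linear}
\[
g(h-\delta)\le t-\frac65(h-\delta)=t+\frac65-\frac65h-\frac35th-\frac35t\mu.
\]
The inequality of the means and the Cauchy--Schwarz inequality give
\[
\frac35t\mu+\frac S{2t\mu}\ge\sqrt{\frac{6S}5}\ge s+\sqrt{\frac{(2-t)\eps}5}.
\]
Put $\eta=1/t-3t/5$. Combining the last three displays, with $s=t-h$, we obtain
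\begin{equation}\label{last}
\sqrt{\frac{2-t}{250}}\le\eta-(h-1)\Bigl(\frac15-\eta\Bigr)+\frac{\eps-G}{2t}.
\end{equation}
Since $t>1.248$ we have $\eta<0.0525$, and so $1/5-\eta>1/7$. If $h\ge1.07$, then $(h-1)/7\ge0.01>\eps/(2t)$. If $h<1.07$, then \eqref{Glow} gives $G>0.168^2>\eps$. In both cases the right side of \eqref{last} is at most $\eta$. Hence $\eta\ge0$, which forces $t<1.3$. But then the left side exceeds $\sqrt{0.0028}>0.0529>\eta$.

Both cases are contradictory, so $\nu\le6/5$.
\end{proof}

\subsection{Open problems}\label{problems}
\begin{enumerate}[A.]
\item Does \eqref{alt1} hold for all $1\le h<t$? If so, then $g\ge\gamma_0$ with $\eps=0$, and the constant $5/6$ in Theorem A becomes $1/(2-2\log\frac32)=0.840\ldots$.
\item For the spaces with $\tau\ge3$ we used only the rate at which the Hilbert function falls. Is there an analogue of Lemma \ref{cyclic} and Proposition \ref{key} for ancestor ideals with three or more generators? Could it lead to $\omega_n^*(\xi)\ge(1-o(1))n$?
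\item Dixit \cite{Di} has carried Po\"els's constant over to $p$-adic numbers. Does the constant $5/6$ carry over as well?
\end{enumerate}

\end{document}
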